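\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mad}{\operatorname{mad}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}

\title{Polynomial-time estimation in monotone single-index models\\ with arbitrary design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The monotone single-index model is a generalized linear model whose link is unknown. It can be estimated without any condition on the link or the covariates, but the estimators known to do so require a search that is exponential in the dimension. The known polynomial-time methods need a Lipschitz link, a margin or a special design. We remove all of these conditions. Our starting point is the observation of Fan and Song [\textit{Ann. Statist.} \textbf{38} (2010) 3567--3604] that a monotone link makes marginal covariances informative about a joint model. We show that, after a reweighting that uses only the design, marginal covariances detect lack of fit on every subset of the sample. Iterating this screening step leads to a polynomial-time estimator that is itself a monotone single-index function. With $n$ observations of $p$ covariates, its $L_1$ risk is $O(p^2n^{-1/3}\log^5 n)$, uniformly over all covariate distributions, all coefficient vectors and all nondecreasing links with values in $[0,1]$. The exponent $1/3$ is minimax optimal. It follows that a halfspace with nearly the Bayes error can be learned in polynomial time under arbitrary monotone label noise.
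\end{abstract}

\section{Introduction}

In many regression problems the response is believed to increase with a linear score, while the form of the increase is unknown. Binary choice with an unspecified error law, current status data and classification with noise that fades away from the boundary are all of this type. They lead to the model
\begin{equation}\label{model}
E(Y\mid X=x)=m(x)=u(x^T\beta^\star),\qquad x\in\R^p,
\end{equation}
where both $\beta^\star$ and the nondecreasing function $u$ are unknown. The level sets of $m$ are halfspaces. A sample of size polynomial in $p$ therefore determines a bounded $m$ to any fixed accuracy, whatever the link and the law of $X$. The difficulty is computational. The likelihood estimator of Cosslett (1983), the rank correlation estimator of Han (1987) and the least squares estimator studied by Balabdaoui, Durot and Jankowski (2019) all optimize over the orderings that linear scores induce on the sample. There can be $n^{\Theta(p)}$ such orderings.

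Efficient methods are available under extra conditions. Under an elliptical design the index can be found by linear regression [Li and Duan (1989)], and Wang et al.\ (2025) treat general monotone links under a Gaussian design. Kalai (2004), Kalai and Sastry (2009) and Kakade et al.\ (2011) allow any bounded design. Their time and sample size are polynomial in the Lipschitz constant of $u$, the norm of $\beta^\star$ and the radius of the design. The same is true of the extensions by Gollakota et al.\ (2023) and Hu, Tian and Yang (2025), while the analysis of monotone noise in Bylander (1998) requires a margin. These guarantees do not cover even a noiseless halfspace under a general design.

For halfspaces, such conditions are known to be unnecessary. Blum et al.\ (1998) and Cohen (1997) learn a halfspace in polynomial time when labels are flipped at a constant rate, which is the case of a link with a single jump. Diakonikolas, Gouleakis and Tzamos (2019), Chen et al.\ (2020) and Diakonikolas, Kane and Tzamos (2021) allow the rate to vary with $x$. The error they guarantee is the largest noise rate, which can be far above the Bayes error, and they do not estimate $m$ without further conditions. For unstructured rates, the statistical query bound of Diakonikolas and Kane (2022) indicates that the Bayes error is out of reach. To the best of our knowledge, it has remained open whether model (\ref{model}) can be estimated in polynomial time, at any polynomial rate, from monotonicity alone.

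We answer this question affirmatively, with the optimal exponent of $n$. The idea comes from variable screening. Fan and Song (2010) use the monotonicity of the link to relate marginal fits to marginal covariances, and then select variables by ranking. Their argument rests on the sign of the product $\{u(t)-u(t')\}(t-t')$. This sign is correct for every pair of points, so it survives restriction to any subset of the sample and any reweighting of that subset. We use this freedom to choose weights under which no point has high leverage. The marginal covariances between the residuals and the standardized covariates then bound the lack of fit, with a constant that does not involve $u$, $\beta^\star$ or the design. Ranking them gives a direction in which the fit improves.

The result goes beyond earlier work in three respects. First, the link may jump and the covariates may have no moments; their numerical precision affects the running time but not the risk. Second, the $L_1$ rate is $n^{-1/3}$ up to logarithms. Even for Lipschitz links, the bound of Kakade et al.\ (2011) is of order $n^{-1/3}$ in squared error, which gives $n^{-1/6}$ in $L_1$. Third, the output is a coefficient vector and a monotone link.

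Several ingredients are borrowed. Turning weak correlations on the level sets of a fit into an accurate fit is the method of Kalai (2004) and of multicalibration [H\'ebert-Johnson et al.\ (2018)]. Our weights are a version of the leverage reduction of Cohen et al.\ (2015). They play the role that the transform of Forster (2002) plays in Diakonikolas, Kane and Tzamos (2021). Our working link imitates the hyperbolic sine used by Ghai, Hazan and Singer (2020). Reuse of the responses is justified by a description length argument, as in Dwork et al.\ (2015). The last step combines the subsampling idea of Kearns and Li (1993) with the leave-one-out argument of Calafiore and Campi (2005).

Section~\ref{s2} gives the model and Section~\ref{s3} the screening procedure. Section~\ref{s4} contains the covariance inequality behind it, and Section~\ref{s5} its properties. The single-index estimator and the main theorem are in Section~\ref{s6}. Section~\ref{s7} discusses what remains open. All proofs are in Section~\ref{s8}.

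\section{Monotone single-index models}\label{s2}

Let $(X_i,Y_i)$, $i=1,\ldots,n$, be independent copies of $(X,Y)\in\R^p\times\R$, where $n\ge2$. We impose two conditions.
\begin{enumerate}
\item[A.] Model (\ref{model}) holds for some $\beta^\star\in\R^p$ and some nondecreasing $u\colon\R\to[0,1]$.
\item[B.] The error $\xi=Y-m(X)$ satisfies $E(e^{t\xi}\mid X)\le e^{t^2/2}$ for all real $t$.
\end{enumerate}
Condition B holds whenever $0\le Y\le1$. Nothing is assumed about the law $P_X$ of $X$.

Until Theorem~\ref{main} we condition on the design $x_1,\ldots,x_n$ and identify $m$ with the vector of values $m_i=m(x_i)$. For $a\in\R^n$ we write $\Pn a=n^{-1}\sum_ia_i$. Products and absolute values of vectors are taken entrywise, and $\|\cdot\|$ is the Euclidean norm. Put
\[
q=p+1,\qquad z_i=(1,x_i^T)^T,\qquad \ell=\lceil\log_2n\rceil+1,\qquad \Lambda=640q\ell .
\]
The symbols $C,C_0,C_1,\ldots$ denote absolute constants. Statements about running time refer to rational data, and ``polynomial'' means polynomial in the number of bits in the data.

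A small ridge parameter will keep certain matrices invertible. Call $\rho\in(0,1]$ \emph{admissible} for the design if for every $\beta$ there is a $\beta'$ with the following properties. The numbers $x_i^T\beta'$ have the same order and the same ties as the numbers $x_i^T\beta$; any two distinct ones differ by at least 1; and
\begin{equation}\label{adm}
\rho\Bigl\{\|\beta'\|^2+\max_i(x_i^T\beta')^2\Bigr\}\le(4n)^{-2}.
\end{equation}
There are finitely many orderings, so every sufficiently small $\rho$ is admissible. The first two requirements form a feasible linear system in $\beta'$. For a rational design of $L$ bits, this system has a solution of size polynomial in $L$ [Schrijver (1986), Chapter 10]. Hence $\rho=2^{-L^C}$ is admissible for a suitable integer $C$. We fix an admissible $\rho$ that depends only on the design, using this value in the rational case. No risk bound below depends on $\rho$.

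\section{Iterative screening with standardized covariates}\label{s3}

We first describe how to standardize the covariates on a nonempty set $S\subset\{1,\ldots,n\}$. Let $N=|S|$ and $\alpha=8q/N$. Given weights $\lambda_i$, $i\in S$, define
\[
M=\rho I+\sum_{i\in S}\lambda_i^2z_iz_i^T,\qquad \tau_i=\lambda_i^2z_i^TM^{-1}z_i .
\]
Start with all weights equal to 1. As long as some leverage $\tau_i$ exceeds $\alpha$, halve $\lambda_i$ for the first such $i$ and recompute. At the end, factor $\alpha M=WDW^T$ with $W$ unit lower triangular and $D$ diagonal. Let $A=\widetilde DW^{-1}$, where $\widetilde D$ is obtained by rounding the diagonal of $D^{-1/2}$ down to powers of 2. Then
\begin{equation}\label{white}
\tfrac14(\alpha M)^{-1}\preceq A^TA\preceq(\alpha M)^{-1}.
\end{equation}
The standardized covariates are $f_i^S=\lambda_iAz_i$ for $i\in S$, and $f_i^S=0$ otherwise. Let $G(S)=\{i\in S\colon\lambda_i=1\}$.

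\begin{lemma}\label{std}
The halving terminates, and $|G(S)|>N/2$. Moreover, $\|f_i^S\|\le1$ for all $i$, and $\sum_i(v^Tf_i^S)^2\le N/(8q)$ whenever $\|v\|\le1$. For a rational design the construction takes polynomial time.
\end{lemma}

Points that lose weight are standardized again among themselves. Let $\Pi$ be a partition of $\{1,\ldots,n\}$. For each cell $B\in\Pi$, put $S_1=B$ and $S_{j+1}=S_j\setminus G(S_j)$. We call the nonempty sets so obtained the \emph{layers} of $\Pi$. By Lemma~\ref{std}, $|S_j|\le2^{1-j}|B|$, so each cell has at most $\ell$ layers.

Let $\mathcal V$ be the set of vectors $s/\lceil\sqrt k\,\rceil$, where $s\in\{-1,0,1\}^q$ has $k\ge1$ nonzero entries. Let $\Phi(\Pi)$ consist of the vectors $\phi\in\R^n$ of the form
\[
\phi_i=\sum_{S\text{ a layer of }\Pi}v_S^Tf_i^S,\qquad v_S\in\mathcal V .
\]
For a residual vector $r$, the entries of
\[
g_S(r)=\sum_{i\in S}r_if_i^S
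\]
are its marginal covariances, uncentered and unnormalized, with the standardized covariates. The maximum of $\Pn(r\phi)$ over $\Phi(\Pi)$ is found by independence screening in each layer. One ranks the entries of $g_S(r)$ by magnitude, keeps the top $k$ with their signs, and chooses the best $k$.

The procedure runs in stages, each of which halves the error bound. It uses a working link $\psi$, the odd function that is linear between consecutive integers and has $\psi(j)=2^j-1$ for $j=0,1,2,\ldots$. Set
\[
\eta=\frac{q}{320\Lambda},\qquad R=\frac{96\Lambda\ell}{\eta}.
\]
Let $\eps_n$ be the smallest integer power of 2 with $\eps_n^3\ge C_0q^3\ell^7/n$, where $C_0$ is a sufficiently large constant. Start with the vector $c=0$. If $\eps_n>1$, return it. Otherwise, for $\eps=1,\frac12,\frac14,\ldots,\eps_n$, run the following stage.
\begin{enumerate}
\item[1.] Set $\theta=0\in\R^n$. Throughout the stage the current fit is $\mu_i=c_i+\eps\psi(\theta_i)$.
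\item[2.] Perform at most $R$ rounds of the following steps.
\begin{enumerate}
\item[(a)] Form the partition $\Pi$ of the indices according to the pair $(c_i,\lfloor480\theta_i\rfloor)$.
\item[(b)] Find $\hat\phi\in\Phi(\Pi)$ that maximizes $\Pn\{(Y-\mu)\phi\}$, and call the maximum $\widehat U$.
\item[(c)] If $\widehat U\le\eps/(8\Lambda)$, go to step 3. Otherwise replace $\theta$ by $\theta+\eta\hat\phi$ and truncate each entry to $[-\ell,\ell]$.
\end{enumerate}
\item[3.] Truncate $\mu$ to $[0,1]$ and round each entry to the nearest multiple of $\eps/2$. The result is the new $c$.
\end{enumerate}
We denote the final vector by $\hat c$.

\section{A lower bound for monotone covariances}\label{s4}

The covariance of a variable with a nondecreasing function of itself is nonnegative. We need a quantitative version that involves no derivative of the function. Write $\mad(Z)=\min_aE|Z-a|$ for the mean absolute deviation about a median. The following inequality is an elementary consequence of Chebyshev's association inequality, and we claim no priority for it.

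\begin{theorem}\label{covthm}
If $T$ is integrable and $u$ is bounded and nondecreasing, then
\[
\cov\{u(T),T\}\ge\mad\{u(T)\}\,\mad(T).
\]
\end{theorem}

Both sides are proportional to the scale of $T$. This is why no bound on $\beta^\star$ is needed. We apply the inequality to a different weighted empirical law in each layer.

\section{Properties of the iterative screening}\label{s5}

\subsection{Population aspect}

We first ask whether a poor fit must produce large marginal covariances when the responses are replaced by their means. The next theorem says that it must, provided that the fit is nearly constant on each cell. The partition and the design are arbitrary.

\begin{theorem}\label{detect}
Assume condition A and $q\le n$. Let $\Pi$ be a partition, and let $\mu\in\R^n$ be within $\delta_B$ of a constant on each cell $B$. Then
\[
\Pn|m-\mu|\le\Lambda\max_{\phi\in\Phi(\Pi)}\Pn\{(m-\mu)\phi\}+\frac{12}{n}\sum_{B\in\Pi}|B|\delta_B+\frac2n .
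\]
In addition, every $\phi\in\Phi(\Pi)$ satisfies
\begin{equation}\label{phisize}
\max_i|\phi_i|\le\ell,\qquad \sum_{i\in B}\phi_i^2\le\frac{3|B|}{2q}\quad\text{for all }B\in\Pi .
\end{equation}
\end{theorem}

In variable screening, a lower bound on the marginal signals has to be assumed. Here such a bound follows from the model whenever the fit is poor.

\subsection{Uniform convergence and the rate}

All rounds use the same responses, so the noise must be controlled over every direction that the procedure might examine. The weights and the matrices $A$ are functions of the layers and the design. The responses therefore enter only through the selected variables, their signs and the decisions to stop. There are few enough such choices for a union bound.

\begin{theorem}\label{fixed}
Under conditions A and B, for every design,
\[
P\bigl(\Pn|\hat c-m|\le2\eps_n\bigr)\ge1-1/n,\qquad\text{where }\eps_n\le Cp(\log n)^{7/3}n^{-1/3}.
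\]
For rational data, $\hat c$ is computed in polynomial time.
\end{theorem}

\begin{remark}
The working link is what yields the exponent $1/3$. An $L_1$ error of $\eps$ may be carried by a fraction $\eps$ of the points, each wrong by a constant. With the identity link and steps of size $\eps$, these points would need $1/\eps$ rounds. The exponential growth of $\psi$ reduces this to a number of rounds that is polynomial in $p$ and $\log n$. Up to such factors, a stage makes $1/\eps$ choices, and the noise level is $(n\eps)^{-1/2}$. This equals $\eps$ at $\eps=n^{-1/3}$.
\end{remark}

\section{A single-index estimator}\label{s6}

The vector $\hat c$ is defined only at the design points and need not obey the model. We now convert it into a monotone single-index function. The inputs are a vector $c\in[0,1]^n$ and a number $\eps\ge1/n$.

A \emph{test of size $N$} consists of a level $s$, uniform on $(0,1)$, and $N$ indices, uniform on $\{1,\ldots,n\}$, all drawn independently. A vector $\beta$ \emph{passes} the test if
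\[
(x_i-x_j)^T\beta\ge1\quad\text{for all drawn indices $i,j$ with }c_i>s\ge c_j .
\]
For each of the $\ell$ sizes $N=4,8,\ldots,2^{\ell+1}$, draw $K_N=\lfloor(4\ell N\eps)^{-1}\rfloor$ independent tests. Let $\beta$ be the vector of least norm that passes all of them, or 0 if there is none. For $s\in(0,1)$ define
\[
\err_s(\beta)=\min_t\frac1n\#\bigl\{i\colon I(x_i^T\beta>t)\ne I(c_i>s)\bigr\},
\]
where $t$ ranges over $-\infty$ and the values $x_i^T\beta$. Let $t_s$ be the smallest minimizer, and put
\[
u_\beta(t)=\int_0^1I(t>t_s)\,ds .
\]
This is a nondecreasing step function with values in $[0,1]$. Repeat the construction $\ell$ times independently, and let $\hat\beta$ be the outcome with the smallest value of $\int_0^1\err_s(\beta)\,ds$. The estimator is
\[
\hat m(x)=u_{\hat\beta}(x^T\hat\beta).
\]

\begin{theorem}\label{proj}
Assume condition A and $\Pn|c-m|\le\eps$. With probability at least $1-1/n$ over the tests, $\Pn|\hat m-m|\le321p\ell^2\eps$.
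\end{theorem}

From now on we take $c=\hat c$ and $\eps=2\eps_n$. The main result of the paper is as follows.

\begin{theorem}\label{main}
Under conditions A and B, for every law $P_X$ on $\R^p$,
\[
E\int|\hat m-m|\,dP_X\le Cp^2(\log n)^5n^{-1/3}.
\]
For rational data, $\hat\beta$ and $u_{\hat\beta}$ are computed in randomized polynomial time.
\end{theorem}

The exponent of $n$ cannot be improved, however much computation is allowed. This is the classical lower bound for monotone regression, which we prove for completeness.

\begin{proposition}\label{lower}
For every $p\ge1$ and every estimator $\tilde m$, there is a model with binary response satisfying conditions A and B in which $E\int|\tilde m-m|\,dP_X\ge n^{-1/3}/18$.
\end{proposition}

The set $\{\hat m>1/2\}$ is a halfspace, possibly empty or the whole space. Theorem~\ref{main} therefore gives a proper learner under monotone noise.

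\begin{corollary}\label{class}
Suppose that $Y\in\{0,1\}$ and condition A holds. The expected error of the linear classifier $I(\hat m>1/2)$ exceeds the Bayes error by at most $Cp^2(\log n)^5n^{-1/3}$.
\end{corollary}

The noise rate here may be asymmetric. It may also equal $1/2$ on a slab of positive probability.

\section{Concluding remarks}\label{s7}

Monotonicity alone makes the single-index model with bounded mean computationally tractable, and efficiency costs nothing in the $L_1$ exponent of $n$. The result also covers real responses that are stochastically increasing in the index, as in transformation models. For each $y$, the indicator $I(Y>y)$ then satisfies conditions A and B.

We do not claim that the factor $p^2\log^5n$ is optimal. In particular, we do not know whether an efficient estimator can have a leading term free of $p$. Our bound carries over to squared error, but the resulting rate $n^{-1/3}$ falls short of the rate $n^{-2/3}$ of isotonic regression. The statistical query bound of Diakonikolas et al.\ (2023) for noisy halfspaces suggests a computational barrier at $n^{-1/2}$ for that loss.

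The constants were chosen to keep the proofs short and are too large for practical use. We report no numerical study.

\section{Proofs}\label{s8}

Besides the bound on solutions of linear systems quoted in Section~\ref{s2}, we use two published results.

\begin{lemma}[Devroye and Lugosi (2001), Chapters 3 and 4]\label{vc}
For a class $\mathcal H$ of sets with Vapnik--Chervonenkis dimension $V\ge1$,
\[
E\sup_{H\in\mathcal H}\Bigl|n^{-1}\sum_{i}I(X_i\in H)-P_X(H)\Bigr|\le C\sqrt{V/n}.
\]
\end{lemma}

\begin{lemma}[Kozlov, Tarasov and Khachiyan (1980)]\label{qp}
Given a rational system of linear inequalities, one can decide in polynomial time whether it is feasible and, if so, find its solution of least Euclidean norm.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{std}]
Since $\tau_i\le\lambda_i^2\|z_i\|^2/\rho$, the weight $\lambda_i$ is halved at most $1+\log_2(n\|z_i\|^2/\rho)$ times. This gives termination. For a rational design it also gives polynomial bounds on the number of steps and on the size of the numbers involved.

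Every halving decreases $M$ in the positive semidefinite order. Just after the last halving of $\lambda_i$ we therefore have $\tau_i>\alpha/4=2q/N$, and $\tau_i$ does not decrease afterwards. As $\sum_i\tau_i\le q$, fewer than $N/2$ weights are ever halved.

By (\ref{white}), $\|f_i^S\|^2\le\tau_i/\alpha\le1$. Also $\sum_if_i^S(f_i^S)^T\preceq AMA^T\preceq\alpha^{-1}I$, which is the remaining claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{covthm}]
We may take $T=Q(V)$, where $Q$ is the quantile function and $V$ is uniform on $(0,1)$. Let $Z=u(T)-u\{Q(1/2)\}$ and $Z'=T-Q(1/2)$. Both are nondecreasing functions of $V$ that vanish at $V=1/2$. Let $a_\pm$ and $b_\pm$ be the means of the positive and negative parts of $Z$ and $Z'$, respectively. Then $\mad\{u(T)\}=a_++a_-$ and $\mad(T)=b_++b_-$.

Apply Chebyshev's association inequality conditionally on $V>1/2$ and on $V<1/2$. This gives $EZZ'\ge2a_+b_++2a_-b_-$. Hence
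\[
\cov(Z,Z')\ge2a_+b_++2a_-b_--(a_+-a_-)(b_+-b_-)=(a_++a_-)(b_++b_-).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detect}]
Let $\beta'$ be the vector that admissibility provides for $\beta^\star$, and put $T_i=x_i^T\beta'$. Then $m_i$ is a nondecreasing function of $T_i$, and
\begin{equation}\label{lip}
|m_i-m_j|\le|T_i-T_j|\quad\text{for all }i,j .
\end{equation}
Put $r=m-\mu$. Fix a layer $S$ of a cell $B$, and let $\bar\mu$ satisfy $|\mu_i-\bar\mu|\le\delta_B$ on $B$. We use the notation $N,\alpha,\lambda_i,M,A$ of Section~\ref{s3} and write $g=g_S(r)$. A subscript $\lambda$ refers to the probability law on $S$ that is proportional to the weights. The main step is to prove that
\begin{equation}\label{layer}
\sum_{i\in G(S)}|r_i|\le320q\|g\|+N(6\delta_B+1/n).
\end{equation}

Call an affine function $h_i=a^Tz_i$ \emph{regular} if $\rho\|a\|^2\le\sum_{i\in S}\lambda_i^2h_i^2$. For such a function put $d=(A^{-1})^Ta$, so that $\lambda_ih_i=d^Tf_i^S$ and $|\lambda_ih_i|\le\|d\|$. By (\ref{white}) and regularity,
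\[
\|d\|^2\le4\alpha\,a^TMa\le8\alpha\sum_{i\in S}\lambda_i^2h_i^2\le8\alpha\|d\|\sum_{i\in S}\lambda_i|h_i| .
\]
Hence $|\sum_{i\in S}\lambda_ir_ih_i|=|d^Tg|\le8\alpha\|g\|\sum_{i\in S}\lambda_i|h_i|$. With $\Gamma=8\alpha\|g\|+\delta_B$, it follows that
\begin{equation}\label{gamma}
|E_\lambda\{(m-\bar\mu)h\}|\le\Gamma E_\lambda|h|\quad\text{for every regular }h .
\end{equation}
The constant function 1 is regular, because $\rho\le1$ and $G(S)$ is nonempty. Thus $|E_\lambda m-\bar\mu|\le\Gamma$.

Next take $h=T-E_\lambda T$, for which
\[
\mad_\lambda(T)\le E_\lambda|h|\le2\mad_\lambda(T).
\]
By (\ref{lip}), we also have $\mad_\lambda(m)\le\mad_\lambda(T)$. If $h$ is regular, Theorem~\ref{covthm} and (\ref{gamma}) give
\[
\mad_\lambda(m)\mad_\lambda(T)\le\cov_\lambda(m,T)\le2\Gamma\mad_\lambda(T).
\]
So $\mad_\lambda(m)\le2\Gamma$; this conclusion is trivial when $\mad_\lambda(T)=0$. If $h$ is not regular, (\ref{adm}) shows that $\lambda_i|h_i|\le1/(4n)$ for all $i\in S$. Since $\sum_i\lambda_i\ge N/2$, we then get $\mad_\lambda(m)\le E_\lambda|h|\le1/(2n)$. In both cases
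\[
E_\lambda|m-\bar\mu|\le2\mad_\lambda(m)+|E_\lambda m-\bar\mu|\le5\Gamma+1/n .
\]
The weights equal 1 on $G(S)$ and sum to at most $N$. Therefore $\sum_{G(S)}|r_i|\le N(5\Gamma+1/n+\delta_B)$. This is (\ref{layer}), since $40\alpha N=320q$.

We now pass from $\|g\|$ to the screening rule. Let $J_S=\max_{v\in\mathcal V}v^Tg$, and let $|g|_{(k)}$ be the $k$th largest absolute entry of $g$. Keeping the top $k$ entries shows that $J_S\ge\sqrt k\,|g|_{(k)}/2$. Hence
\[
\|g\|^2\le4J_S^2\sum_{k=1}^q\frac1k\le4\ell^2J_S^2,
\]
and $320q\|g\|\le\Lambda J_S$. The sets $G(S)$, taken over the layers of $B$, partition $B$. The sizes of these layers add up to at most $2|B|$. Moreover, $\sum_SJ_S=n\max_{\phi\in\Phi(\Pi)}\Pn(r\phi)$. Summing (\ref{layer}) over all layers proves the first assertion.

Each index belongs to at most $\ell$ layers, so $|\phi_i|\le\ell$. By Lemma~\ref{std} and the triangle inequality,
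\[
\Bigl(\sum_{i\in B}\phi_i^2\Bigr)^{1/2}\le\sum_{j\ge1}\Bigl(\frac{2^{1-j}|B|}{8q}\Bigr)^{1/2}.
\]
Since $(1-2^{-1/2})^{-2}<12$, this completes the proof of (\ref{phisize}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
The claim is trivial if $\eps_n>1$. Otherwise, for $C_0$ large enough, $q\le n$ and $\eps_n\ge40/n$, and there are at most $\ell$ stages. We first control the noise and then analyze a single stage.

In the stage with parameter $\eps$, the entries of $c$ are multiples of $\eps$ in $[0,1]$. Each partition therefore has at most $(1/\eps+1)(960\ell+1)$ cells. Each cell has at most $\ell$ layers, and $|\mathcal V|\le3^q$. The outcome of a round is either a vector $\hat\phi$ or the decision to stop. It thus takes at most $\exp(C_1q\ell^2/\eps)$ values.

Given the design, the state $(c,\theta)$ is determined by the outcomes of the preceding rounds. Let $\mathcal F_\eps$ be the union of the families $\Phi(\Pi)$ that can occur in this stage, over all possible response vectors. This set is not random. Since $R\le Cq\ell^3$ and the earlier stages have parameters $2\eps,4\eps,\ldots$,
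\[
\log|\mathcal F_\eps|\le\log R+R\sum_{j\ge0}\frac{C_1q\ell^2}{2^j\eps}\le\frac{C_2q^2\ell^5}{\eps}.
\]
For $\phi\in\mathcal F_\eps$, condition B and (\ref{phisize}) give
\[
P\Bigl(|\Pn(\xi\phi)|>\frac{\eps}{16\Lambda}\Bigr)\le2\exp\Bigl(-\frac{\eps^2qn}{768\Lambda^2}\Bigr)=2\exp\Bigl(-\frac{\eps^2n}{C_3q\ell^2}\Bigr).
\]
As $\eps\ge\eps_n$, the last exponent has absolute value at least $(C_0/C_3)q^2\ell^5/\eps$. Take $C_0\ge C_3(C_2+1)$. Outside an event of probability at most $2\ell\exp(-q^2\ell^5)\le1/n$, we then have
\begin{equation}\label{noise}
|\Pn(\xi\phi)|\le\frac{\eps}{16\Lambda}\quad\text{for every stage $\eps$ and every }\phi\in\mathcal F_\eps .
\end{equation}

Assume (\ref{noise}). We show that a stage which starts with $\Pn|m-c|\le3\eps$ reaches step 3 with $\Pn|m-\mu|\le\eps$. The new $c$ then has error at most $5\eps/4\le3(\eps/2)$. The starting hypothesis holds for $\eps=1$, so the error bound of the theorem follows by induction.

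Consider one round, and write
\[
\Delta=\Pn|m-\mu|,\qquad U=\max_{\phi\in\Phi(\Pi)}\Pn\{(m-\mu)\phi\}\ge0,\qquad \omega_i=\eps+|\mu_i-c_i| .
\]
Then $\Pn\omega\le4\eps+\Delta$. Within distance 1 of $\theta_i$, the slope of $\psi$ is at most $2^{\lfloor|\theta_i|\rfloor+1}\le2\{1+|\psi(\theta_i)|\}$. Hence
\begin{equation}\label{slope}
\eps|\psi(\theta_i+t)-\psi(\theta_i)|\le2\omega_i|t|\quad\text{for }|t|\le1 .
\end{equation}
For a cell $B$ let $\omega_B=\min_{i\in B}\omega_i$. Apply (\ref{slope}) at an index attaining this minimum. It shows that $\mu$ is within $\delta_B=\omega_B/240$ of its value there throughout $B$. As $c$ is constant on $B$, it also shows that $\omega_i\le\frac43\omega_B$ on $B$. Theorem~\ref{detect} now gives
\[
\Delta\le\Lambda U+\frac{\Pn\omega}{20}+\frac2n\le\Lambda U+\frac{\Delta}{20}+\frac{\eps}{4},
\]
and therefore
\begin{equation}\label{delta}
\Delta\le2\Lambda U+\eps/2 .
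\end{equation}
If the round stops, (\ref{noise}) gives $U\le3\eps/(16\Lambda)$. Then $\Delta\le\eps$, as required.

It remains to show that one of the $R$ rounds stops. Suppose that the current round does not, and put $\gamma=\Pn\{(m-\mu)\hat\phi\}$. By (\ref{noise}),
\[
\gamma\ge\widehat U/2>\frac{\eps}{16\Lambda},\qquad U\le\tfrac32\widehat U\le3\gamma .
\]
Together with (\ref{delta}), this yields $\Pn\omega\le\frac92\eps+2\Lambda U\le78\Lambda\gamma$. By (\ref{phisize}),
\begin{equation}\label{curv}
\Pn(\omega\hat\phi^2)\le\frac1n\sum_{B}\frac43\,\omega_B\,\frac{3|B|}{2q}\le\frac{2\,\Pn\omega}{q}\le\frac{156\Lambda\gamma}{q}.
\end{equation}

Let $b(t)=\int_0^t\psi\ge0$, and consider the expected working loss
\[
\Psi(\theta)=\Pn\{\eps b(\theta)-(m-c)\theta\}.
\]
Its $i$th summand is convex in $\theta_i$, with derivative $\mu_i-m_i$. Because $\eps\psi(\ell)\ge1\ge|m_i-c_i|$, this summand is minimized at a point of $[-\ell,\ell]$. Two facts follow. Truncation to $[-\ell,\ell]$ does not increase $\Psi$, and
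\[
\Psi\ge-\ell\,\Pn|m-c|\ge-3\eps\ell .
\]
Since $|\eta\hat\phi_i|\le\eta\ell\le1$, we may use (\ref{slope}) and (\ref{curv}) to obtain
\[
\Psi(\theta+\eta\hat\phi)-\Psi(\theta)\le-\eta\gamma+\eta^2\Pn(\omega\hat\phi^2)\le-\frac{\eta\gamma}{2}<-\frac{\eta\eps}{32\Lambda}.
\]
The stage starts at $\Psi(0)=0$. After $R$ updates we would have $\Psi<-3\eps\ell$, which is impossible. So some round stops.

Finally, there are at most $\ell R=O(q\ell^4)$ rounds in all, and each has at most $n$ layers. By Lemma~\ref{std}, the vectors $f_i^S$ have polynomial size and are found in polynomial time. Each $\theta_i$ is an integer plus a sum of at most $\ell R$ terms $\eta v^Tf_i^S$, and $\psi$ is piecewise linear with integer coefficients. The procedure thus runs in polynomial time in exact arithmetic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
Since $c_i=\int_0^1I(c_i>s)\,ds$, every $\beta$ satisfies
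\begin{equation}\label{levels}
\frac1n\sum_i|u_\beta(x_i^T\beta)-c_i|\le\int_0^1\err_s(\beta)\,ds .
\end{equation}
We show that a single repetition makes the right side at most $320p\ell^2\eps$ with probability at least $1/2$. The theorem then follows from (\ref{levels}), the triangle inequality and $2^{-\ell}\le1/n$.

Call a test \emph{clean} if $I(c_i>s)=I(m_i>s)$ for all its indices. A test of size $N$ fails to be clean with probability at most $N\,\Pn|c-m|\le N\eps$. Hence all the tests drawn are clean with probability at least $1-\sum_NK_NN\eps\ge3/4$.

In a clean test, $c_i>s\ge c_j$ implies $m_i>m_j$, and so $x_i^T\beta^\star>x_j^T\beta^\star$. A large multiple of $\beta^\star$ therefore passes every clean test. Let $\tilde\beta$ be the vector of least norm that passes the clean tests among those drawn. It is always defined, and it is the outcome of the repetition when all tests are clean.

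Fix $N$ and draw one further test of size $N$. Consider the vector of least norm that passes all clean tests in the enlarged collection. By the Karush--Kuhn--Tucker conditions and Carath\'eodory's theorem, it is a nonnegative combination of the normals of at most $p$ active inequalities. It stays optimal as long as the tests that supply these inequalities are retained. So there are at most $p$ tests whose individual deletion changes the solution. If the new test is clean and $\tilde\beta$ fails it, then the new test is one of these. The $K_N+1$ tests of size $N$ are exchangeable given the others, and hence
\begin{equation}\label{loo}
P(\tilde\beta\text{ fails the new test})\le\frac{p}{K_N+1}+N\eps\le5p\ell N\eps .
\end{equation}

We next bound the same probability from below. Fix $\beta$ and $s$ with $\err_s(\beta)\ge4/N$, and let $k=\lceil n\err_s(\beta)/2\rceil$. Call an index \emph{high} if $c_i>s$, and \emph{low} otherwise. The largest threshold misclassifies exactly the high indices, so there are at least $n\err_s(\beta)\ge k$ of them. Let $t$ be the $k$th smallest value of $x_i^T\beta$ among the high indices. The threshold just below $t$ misclassifies at most $k-1$ high indices. It must therefore misclassify at least $n\err_s(\beta)-k+1\ge k$ low indices, all with $x_j^T\beta\ge t$.

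We have found $k$ high indices with score at most $t$ and $k$ low indices with score at least $t$. The vector $\beta$ fails any test at level $s$ that meets both groups. This happens with probability at least
\[
1-2(1-k/n)^N\ge1-2e^{-2}>1/2 .
\]
Comparison with (\ref{loo}) gives
\[
E\int_0^1I\{\err_s(\tilde\beta)\ge4/N\}\,ds\le10p\ell N\eps .
\]

A nonzero value of $\err_s$ lies in $[1/n,1/2]$, and $2^{\ell+1}\ge4n$. Thus
\[
\err_s\le\sum_N\frac8N\,I(\err_s\ge4/N),
\]
where the sum is over the $\ell$ test sizes. Consequently $E\int_0^1\err_s(\tilde\beta)\,ds\le80p\ell^2\eps$. By Markov's inequality, the integral is at most $320p\ell^2\eps$ with probability at least $3/4$. With probability at least $1/2$, this holds and all tests are clean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorems~\ref{fixed} and~\ref{proj}, and since $|\hat m-m|\le1$,
\[
E\,\Pn|\hat m-m|\le642p\ell^2\eps_n+2/n\le Cp^2(\log n)^{13/3}n^{-1/3}.
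\]
For every $x$,
\[
|\hat m(x)-m(x)|=\int_0^1I\bigl(x\in\{\hat m>s\}\,\triangle\,\{m>s\}\bigr)\,ds .
\]
Each of the two level sets is an open or closed halfspace, the empty set or $\R^p$. Symmetric differences of such sets form a class of Vapnik--Chervonenkis dimension at most $Cp$. By Lemma~\ref{vc},
\[
E\int|\hat m-m|\,dP_X\le E\,\Pn|\hat m-m|+C\sqrt{p/n},
\]
which gives the risk bound.

The vector $\hat c$ is computed in polynomial time by Theorem~\ref{fixed}. Its entries lie on a dyadic grid of $O(n)$ points. A level $s$ matters only through the grid interval that contains it, so all integrals over $s$ are finite sums. The tests of one repetition contain at most $\sum_NK_NN\le n$ indices in total. Lemma~\ref{qp} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
We use Assouad's method. Let $K=\lceil2n^{1/3}\rceil\le3n^{1/3}$. Let the first covariate be uniform on $\{1,\ldots,K\}$ and the others be zero. For $\sigma\in\{0,1\}^K$, let $Y$ be Bernoulli with mean
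\[
u_\sigma(k)=\frac14+\frac{k-1+\sigma_k}{2K}
\]
when the first covariate equals $k$. Each $u_\sigma$ is nondecreasing, with values in $[1/4,3/4]$.

Suppose that $\sigma$ and $\sigma'$ differ only in coordinate $k$. The Kullback--Leibler divergence between the two laws of the sample is at most
\[
\frac nK\cdot\frac{16}{3}\cdot\frac1{4K^2}\le\frac16 .
\]
By Pinsker's inequality their total variation distance is below $1/3$. The absolute error of $\tilde m$ at the $k$th point, averaged over the two laws, is therefore at least $\frac12\cdot\frac1{2K}\cdot\frac23=\frac1{6K}$. Averaging over $k$ and $\sigma$ proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class}]
The excess error is the integral of $|2m-1|$ over the set where $I(\hat m>1/2)\ne I(m>1/2)$. On that set $|2m-1|\le2|\hat m-m|$. Now apply Theorem~\ref{main}.
\end{proof}

\section*{References}
{\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

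Balabdaoui, F., Durot, C. and Jankowski, H. (2019). Least squares estimation in the monotone single index model. \textit{Bernoulli} \textbf{25}.

Blum, A., Frieze, A., Kannan, R. and Vempala, S. (1998). A polynomial-time algorithm for learning noisy linear threshold functions. \textit{Algorithmica} \textbf{22}.

Bylander, T. (1998). Learning noisy linear threshold functions. Technical report.

Calafiore, G. and Campi, M. C. (2005). Uncertain convex programs: Randomized solutions and confidence levels. \textit{Math. Program.} \textbf{102}.

Chen, S., Koehler, F., Moitra, A. and Yau, M. (2020). Classification under misspecification: Halfspaces, generalized linear models, and evolvability. In \textit{NeurIPS}.

Cohen, E. (1997). Learning noisy perceptrons by a perceptron in polynomial time. In \textit{FOCS}.

Cohen, M. B., Lee, Y. T., Musco, C., Musco, C., Peng, R. and Sidford, A. (2015). Uniform sampling for matrix approximation. In \textit{ITCS}.

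Cosslett, S. R. (1983). Distribution-free maximum likelihood estimator of the binary choice model. \textit{Econometrica} \textbf{51}.

Devroye, L. and Lugosi, G. (2001). \textit{Combinatorial Methods in Density Estimation}. Springer.

Diakonikolas, I., Diakonikolas, J., Kane, D. M., Wang, P. and Zarifis, N. (2023). Near-optimal bounds for learning Gaussian halfspaces with random classification noise. In \textit{NeurIPS}.

Diakonikolas, I., Gouleakis, T. and Tzamos, C. (2019). Distribution-independent PAC learning of halfspaces with Massart noise. In \textit{NeurIPS}.

Diakonikolas, I. and Kane, D. M. (2022). Near-optimal statistical query hardness of learning halfspaces with Massart noise. In \textit{COLT}.

Diakonikolas, I., Kane, D. M. and Tzamos, C. (2021). Forster decomposition and learning halfspaces with noise. In \textit{NeurIPS}.

Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). Generalization in adaptive data analysis and holdout reuse. In \textit{NeurIPS}.

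Fan, J. and Song, R. (2010). Sure independence screening in generalized linear models with NP-dimensionality. \textit{Ann. Statist.} \textbf{38} 3567--3604.

Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \textit{J. Comput. System Sci.} \textbf{65}.

Ghai, U., Hazan, E. and Singer, Y. (2020). Exponentiated gradient meets gradient descent. In \textit{ALT}.

Gollakota, A., Gopalan, P., Klivans, A. and Stavropoulos, K. (2023). Agnostically learning single-index models using omnipredictors. In \textit{NeurIPS}.

Han, A. K. (1987). Non-parametric analysis of a generalized regression model: The maximum rank correlation estimator. \textit{J. Econometrics} \textbf{35}.

H\'ebert-Johnson, U., Kim, M. P., Reingold, O. and Rothblum, G. N. (2018). Multicalibration: Calibration for the (computationally-identifiable) masses. In \textit{ICML}.

Hu, L., Tian, K. and Yang, C. (2025). Omnipredicting single-index models with multi-index models. In \textit{STOC}.

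Kakade, S. M., Kalai, A. T., Kanade, V. and Shamir, O. (2011). Efficient learning of generalized linear and single index models with isotonic regression. In \textit{NeurIPS}.

Kalai, A. T. (2004). Learning monotonic linear functions. In \textit{COLT}.

Kalai, A. T. and Sastry, R. (2009). The Isotron algorithm: High-dimensional isotonic regression. In \textit{COLT}.

Kearns, M. and Li, M. (1993). Learning in the presence of malicious errors. \textit{SIAM J. Comput.} \textbf{22}.

Kozlov, M. K., Tarasov, S. P. and Khachiyan, L. G. (1980). The polynomial solvability of convex quadratic programming. \textit{USSR Comput. Math. Math. Phys.} \textbf{20}.

Li, K.-C. and Duan, N. (1989). Regression analysis under link violation. \textit{Ann. Statist.} \textbf{17}.

Schrijver, A. (1986). \textit{Theory of Linear and Integer Programming}. Wiley.

Wang, P., Zarifis, N., Diakonikolas, I. and Diakonikolas, J. (2025). Robustly learning monotone single-index models. Preprint.
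\par}

\end{document}
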